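# On the Number of Generators of Uniform High Rank Lattices in Orthogonal and Symplectic Groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lubotzky and Slutsky proved that a non-uniform lattice of co-volume $v$ in a high rank simple Lie group $H$ is generated by $O_H(\log v)$ elements. For uniform lattices, the best general bound so far is $o(v)$. We prove that if $H$ has type $B_n$, $C_n$ or $D_n$, then every lattice is generated by $O_H(v^{c/n^2})$ elements, where $c$ is an absolute constant. We also obtain the logarithmic bound for the uniform lattices which contain a suitable sub-lattice of small co-volume. For arbitrary uniform lattices the logarithmic bound remains open.

## 1. Introduction

Let $H$ be a connected simple Lie group with finite centre, real rank at least $2$ and Haar measure $\mu$. For a lattice $\Gamma\le H$, let $d(\Gamma)$ be its minimal number of generators and put $v=\mu(H/\Gamma)$. Gelander [Ge11] proved that $d(\Gamma)=O_H(v)$, for groups of any rank. Abért, Gelander and Nikolov [AGN17] conjectured that $d(\Gamma)=o(v)$ in high rank, and proved it for subgroups of a fixed right-angled lattice.

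Lubotzky and Slutsky [LS22] showed that $d(\Gamma)=O_H(\log v)$ for **non-uniform** lattices. They also constructed uniform lattices for which $d(\Gamma)$ is at least a constant times $\log v$, but obtained no new upper bound in the uniform case.

The conjecture was later proved by Frączyk, Mellick and Wilkens [FMW23] for torsion-free lattices, and by Slutsky [Sl26] in general. For torsion-free lattices of large injectivity radius $R$, [Sl26] gives $d(\Gamma)=O_H(vR^{(1-r)/2}\log^2R)$, where $r$ is the real rank. Since $R=O(\log v)$, this saves at most a power of $\log v$. We know of no earlier bound $O(v^\theta)$ with $\theta<1$ which holds for all lattices in a given $H$.

From now on, $H$ has absolute type $B_n$ or $C_n$ with $n\ge3$, or $D_n$ with $n\ge5$. We scale $\mu$ so that always $v\ge2$, and take logarithms in base $2$. The letter $c$ denotes absolute positive constants and $C$ denotes constants depending only on $H$. Both may change from line to line.

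**Theorem 1.1.** *There is an absolute constant $c$ such that, for every such $H$, every lattice $\Gamma\le H$ satisfies*
$$d(\Gamma)\le C\,\mu(H/\Gamma)^{c/n^2}.$$

There is no assumption on torsion, injectivity radius or field of definition. The exponent tends to $0$ with $n$, even when the real rank stays equal to $2$. We do not optimize $c$, and the theorem is new only when $n$ is large.

A uniform lattice in $H$ comes from a Hermitian space $V$ over a number field or a quaternion algebra (see Section 2). Call a subspace $W\le V$ *admissible* if its rank is at least $5$ and its isometry group has real rank at least $2$. The elements of $\Gamma$ acting trivially on $W^\perp$ give a lattice in that smaller group. Let $v_W$ be its co-volume. Our second result says that one such sub-lattice controls $d(\Gamma)$.

**Theorem 1.2.** *For every uniform lattice $\Gamma\le H$ and every admissible $W$,*
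$$d(\Gamma)\le C\,(v_W+\log v).$$

Thus the logarithmic bound of [LS22] holds for uniform lattices whenever some $v_W$ is $O(\log v)$. Theorem 1.2 also has consequences for small $n$.

**Corollary 1.3.** *Fix a commensurability class of uniform lattices in $H$, defined by a group $G$ and a space $V$ of rank at least $6$.*

*(a) The principal congruence subgroups of a fixed principal arithmetic group in this class satisfy $d(\Gamma)=O(v^{\kappa/\dim G})$. Here $\kappa=10$, $55$ or $45$, according as $V$ is quadratic, quaternionic Hermitian or quaternionic skew-Hermitian.*

*(b) Every lattice in the class has subgroups of arbitrarily large finite index with a bounded number of generators.*

The statement one would most like is $d(\Gamma)=O_H(\log v)$ for all lattices in all high rank $H$. We neither prove nor disprove it, and we do not treat type $A_n$, type $D_4$ or the exceptional types. Section 5 explains where our method stops.

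Here is the plan of the proof. As in [LS22], the congruence subgroup property reduces the problem to finding *some* finite index subgroup with few generators. There it is supplied by the theorem of Sharma and Venkataramana [SV05], which needs unipotent elements of $\Gamma$. We replace that theorem by two steps.

1. In Section 3 we show that the sub-lattice attached to $W$, together with boundedly many further elements, generates a subgroup of finite index. The argument adapts Kneser's geometric approach to the congruence subgroup problem [Kn79], as extended by Rapinchuk and Tomanov (see [PR94, Ch. 9]). Erovenko and Rapinchuk [ER06] used that approach to prove bounded generation of isotropic orthogonal groups. See [CV09] for related results on subgroups containing a smaller lattice.
2. In Section 4 we find an admissible $W$ with $v_W\le Cv^{c/n^2}$. This uses Prasad's volume formula and a variant of Flanders' theorem [Fl62] on spaces of matrices of small rank.

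## 2. Principal Arithmetic Groups and Hermitian Forms

We may assume that $H$ is centre-free and, by [LS22], that $\Gamma$ is uniform. By Margulis' arithmeticity theorem and the classification of classical groups [PR94, §2.3], $\Gamma$ arises as follows.

There are a number field $k$, a division algebra $D$ with its standard involution, and a right $D$-space $V$ with an anisotropic form $h$ satisfying
$$h(x\alpha,y\beta)=\bar\alpha h(x,y)\beta,\qquad h(y,x)=\epsilon\,\overline{h(x,y)}.$$
One of the following holds:

- (I) $D=k$ and $\epsilon=1$;
- (II) $D$ is a quaternion algebra and $\epsilon=1$;
- (III) $D$ is a quaternion algebra and $\epsilon=-1$.

Let $G$ be the simply connected cover of $SU(V,h)$. There is an archimedean place $w_0$ with an isogeny $\phi:G(k_{w_0})\to H$, and $G$ is compact at the other archimedean places. The lattice $\Gamma$ is commensurable with the image of an arithmetic subgroup of $G(k)$.

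*Rank* means dimension over $D$, and we assume $\operatorname{rank}V\ge5$. Since $h$ is anisotropic, the Hasse principle shows that there is a compact place. In particular $k$ has a real place.

For $U\le V$, let $G_U$ be the pointwise stabilizer of $U^\perp$. For vectors $a,b,\dots$, let $G^{a,b,\dots}$ be their common stabilizer. Write $\mathbb A'$ for the adeles without the component $w_0$. We use the following standard consequences of Witt's theorem, the Hasse principle and strong approximation ([PR94, Theorems 6.4, 6.6, 7.12], [Sc85, Ch. 10]).

**(F1)** Suppose that $\operatorname{rank}U\ge4$ and $G_U(k_{w_0})$ is non-compact. Then $G_U(k)$ is dense in $G_U(\mathbb A')$, and a $G_U$-torsor with points over all completions has a $k$-point. If a sphere $\{u\in U:h(u,u)=\beta\}$ with $\beta\ne0$ has points over all completions, then its $k$-points are dense in its $\mathbb A'$-points.

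**(F2)** Two tuples in $V\otimes k_w$ with the same invertible Gram matrix, and with orthogonal complements of rank at least $3$, are conjugate under $G(k_w)$ if $w\ne w_0$. This also holds for $w=w_0$ if their stabilizers are non-compact.

### 2.1 Co-volumes

By [BP89, Prop. 1.4], $\Gamma$ lies in $\Gamma_0=N_H(\phi(\Lambda))$, where $\Lambda=G(k)\cap P$ and $P=\prod_{\mathfrak p}P_{\mathfrak p}$ is a product of parahoric subgroups. Put $Q=\Gamma_0/\phi(\Lambda)$, and let $T$ be the set of primes at which $P_{\mathfrak p}$ is not hyperspecial. Write $d_k$ and $\mathcal D_k$ for the degree and absolute discriminant of $k$, and $q_{\mathfrak p}$ for the size of the residue field. By [Be07, §4.1] and [BL12, Props. 4.1, 4.2],
$$d_k+|T|+\log|Q|\le C\log v. \tag{1}$$

Let $\Gamma_1=G(k)\cap\phi^{-1}(\Gamma)$. It lies in $\Lambda$, because parahoric subgroups are self-normalizing. Let $K$ be its closure in $P$, and put $j=[P:K]$. Then $j\le[\Gamma_0:\Gamma]\le v$. For admissible $W$, the number $v_W$ is the co-volume of $\Gamma_1\cap G_W$ in $G_W(k_{w_0})$.

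Prasad's formula [Pr89, Theorem 3.7] gives the co-volume of $\Lambda$ as
$$\nu=\mathcal D_k^{\dim G/2}\,\mathfrak d^{(2n-1)/2}\Big(\prod_{i=1}^n\frac{m_i!}{(2\pi)^{m_i+1}}\Big)^{d_k}\prod_{\mathfrak p}e(P_{\mathfrak p}).$$
Here the $m_i$ are the exponents of $G$. The number $\mathfrak d$ is $1$ for inner forms, and otherwise is the norm of the relative discriminant of the associated quadratic extension. All $e(P_{\mathfrak p})$ exceed $1$, and $e(P_{\mathfrak p})\ge2^{n-1}$ if $\mathfrak p\in T$ is unramified in that extension [Pr89, Prop. 2.10]. Hence, for large $n$,
$$\nu\ge(2^{d_k}\mathcal D_k)^{n^2/2}\prod_{\mathfrak p}e(P_{\mathfrak p}),\qquad \nu\ge(2^{d_k+|T|}\mathcal D_k\mathfrak d)^{n/4}. \tag{2}$$

The centre of $G$ has order at most $4$. The index and class number estimates of [BP89, §§2, 5, 6], collected in [Be07, §§2, 3.3], therefore give $|Q|\le(2^{d_k+|T|}\mathcal D_k\mathfrak d)^c$. So $|Q|\le\nu^{1/2}$ for large $n$. Since $\nu j\le Cv|Q|$, we obtain
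$$\nu j\le Cv^2\qquad(n\text{ large}). \tag{3}$$

### 2.2 Reduction to Congruence Subgroups

The congruence kernel of $G$ is central, and the Margulis–Platonov conjecture holds for $G$ [PR94, Ch. 9]. By [PR96], the order of the kernel is at most the number of roots of unity in $k$, which is $2$. Thus $\Gamma_1$ has index at most $2$ in the congruence subgroup $\Gamma_2=G(k)\cap K$, and
$$d(\Gamma)\le2\,d(\Gamma_2)+\log|Q|. \tag{4}$$

The next lemma is a version of [LS22, §3.2] for fields of unbounded degree.

**Lemma 2.1.** *Let $S$ be the set of primes with $\mathfrak p\in T$, or $q_{\mathfrak p}\le3$, or $P_{\mathfrak p}\not\subset K$. Then $K$ is topologically generated by $d(K)\le C(d_k+|S|)$ elements, and $d_k+|S|\le C\log v$.*

*Proof.* List the primes of $S$ outside $T$ with $q_{\mathfrak p}>3$ as $\mathfrak p_1,\mathfrak p_2,\dots$. The groups $P_{\mathfrak p_i}$ are perfect. The product of the indices of the projections of $K\cap\prod_{s\le i}P_{\mathfrak p_s}$ to $P_{\mathfrak p_i}$ is at most $j$. So at most $\log j$ of these projections are proper. The same holds with $s\ge i$. If both projections were onto, taking commutators would give $P_{\mathfrak p_i}\subset K$. Hence $|S|\le|T|+2d_k+2\log j$, and (1) gives the second claim.

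Write $K=K_S\times\prod_{\mathfrak p\notin S}P_{\mathfrak p}$. Each $P_{\mathfrak p}$ embeds in $GL_N(\mathcal O_{\mathfrak p})$ with $N=N(H)$. A closed pro-$p$ subgroup of this group needs at most $C[k_{\mathfrak p}:\mathbb Q_p]$ generators if $\mathfrak p\mid p$. Indeed, the congruence subgroup of level $p^2$ is uniform, and the $p$-part of its index is at most $p^{2N^2[k_{\mathfrak p}:\mathbb Q_p]}$. If $\mathfrak p\nmid p$, it needs at most $3N/2$ generators [Is72]. So every Sylow subgroup of $K_S$ is generated by $C(d_k+|S|)$ elements. By the Guralnick–Lucchini theorem [Gu89, Lu89], one more suffices for $K_S$.

The second factor of $K$ is an extension of a product of finite quasi-simple groups by a pro-nilpotent group with at most $Cd_k$ generators. Each simple quotient occurs at most $d_k$ times, so that product is generated by $2d_k$ elements. ∎

The main results now reduce to two statements.

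**Theorem 2.2.** *Let $W$ be admissible and let $\Gamma'\le G(k)$ be a congruence subgroup. Then $\Gamma'\cap G_W$, together with $\operatorname{rank}W^\perp$ suitable elements of $\Gamma'$, generates a congruence subgroup of $G(k)$.*

**Theorem 2.3.** *If $n$ is large, there is an admissible $W$ such that $G_W(k)\cap K$ has co-volume at most $(\nu j)^{c/n^2}$, in Prasad's normalization.*

**Proposition 2.4.** *Theorems 2.2 and 2.3 imply Theorems 1.1 and 1.2.*

*Proof.* Apply Theorem 2.2 to $\Gamma_2$. The resulting subgroup contains a normal congruence subgroup of $\Gamma_2$, and the quotient of $\Gamma_2$ by the latter is a quotient of $K$. Therefore
$$d(\Gamma_2)\le d(\Gamma_2\cap G_W)+\operatorname{rank}V+d(K). \tag{5}$$
Only finitely many Lie groups $G_W(k_{w_0})$ occur for a given $H$. So [Ge11] bounds $d(\Gamma_2\cap G_W)$ by $C$ times its co-volume. With (1), (4) and Lemma 2.1, this proves Theorem 1.2.

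For large $n$, the same inequalities with Theorem 2.3 and (3) prove Theorem 1.1. For bounded $n$, it follows from [Ge11] after increasing $c$. ∎

## 3. Adding One Generator at a Time

We prove Theorem 2.2. Join $W$ to $V$ by a chain of subspaces, each of corank one in the next. At each stage, shrink the congruence subgroup of the larger group until its intersection with the smaller group lies in the part already generated. It therefore suffices to treat
$$V=W\perp aD,\qquad \Gamma'=G(k)\cap\prod K_{\mathfrak p},$$
with compact open subgroups $K_{\mathfrak p}$. At compact places put $K_w=G(k_w)$.

### 3.1 The General Case

Assume first that $W\otimes k_{w_0}$ contains two hyperbolic planes over $D\otimes k_{w_0}$. This holds for every admissible $W$, except in case (III) when $D$ splits at the real place $w_0$ and $G_W$ has real rank $2$ or $3$. The assumption gives:

**(R)** If $y,x\in V$ are independent and $h(y,y)=h(a,a)$, then $\{y,x\}^\perp$ contains a hyperbolic plane at $w_0$. So $G^{y,x}$ is non-compact there, and the spheres in $\{y,x\}^\perp$ have $k_{w_0}$-points.

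Choose $g\in\Gamma'$ with $b=ga\notin aD$, and a non-zero vector $e\perp a,b$. Let $b'$ be the projection of $b$ to $W$. We show that $\Delta=\langle\Gamma'\cap G^a,g\rangle$ is a congruence subgroup.

**Step 1: edges.** For $\gamma,\gamma'\in\Gamma'$, write $\gamma a\sim\gamma'a$ if $\gamma\Delta=\gamma'\Delta$. This is a well-defined $\Gamma'$-invariant equivalence relation on $\Gamma'a$, and $a\sim b$. Call a pair in the orbit $\Gamma'(a,b)$ an *edge*. The two ends of an edge are equivalent.

A rational pair which lies in $K_{\mathfrak p}(a,b)$ for every $\mathfrak p$ is an edge. Indeed, the elements of $G$ carrying $(a,b)$ to it form a $G^{a,b}$-torsor. By (F2) and (F1) this torsor has a rational point, and strong approximation moves that point into $\prod K_{\mathfrak p}$.

**Step 2: the bad places.** Fix a finite set $S\not\ni w_0$ containing the compact places, the dyadic primes and the primes ramified in $D$. Enlarge it so that, for $\mathfrak p\notin S$:

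- $K_{\mathfrak p}$ is the stabilizer of a self-dual lattice $M_{\mathfrak p}$ over a maximal order;
- $M_{\mathfrak p}$ contains $a,b,e$, and these vectors have a unimodular Gram matrix.

At such primes Witt's theorem holds integrally. Tuples which are independent modulo $\mathfrak p$ and have the same Gram matrix are conjugate under the isometries of $M_{\mathfrak p}$. They are conjugate under $K_{\mathfrak p}$ if that matrix is unimodular and the complement has rank at least $3$.

Let $X$ be the sphere through $a$. For $y,x\in X$ put
$$Z(y,x)=\{z\in X: h(z,y)=h(z,x)=h(a,b)\}.$$
When $y,x$ span a non-degenerate plane, this is a translate of a sphere $h(u,u)=\beta(y,x)$ in $\{y,x\}^\perp$. The value $\beta$ is a rational function of $h(y,x)$. It tends to $h(a,a)$ as $h(y,x)\to\infty$ along scalars, so it is generically invertible.

For $w\in S$, let $\Omega_w$ be the set of $(y,x)\in X(k_w)^2$ such that $(z,y),(z,x)\in K_w(a,b)$ for some $z$. It contains the image of $K_w\times(K_w\cap G^a)$ under the map
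$$(\gamma,\sigma)\mapsto(\gamma b,\gamma\sigma b).$$
This map $G\times G^a\to X\times X$ is dominant. Indeed, $h(b,\sigma b)$ takes generic values, and generic pairs with equal Gram matrices are conjugate over $\bar k$. So $\Omega_w$ has non-empty interior.

As $\Omega_w$ is $K_w$-invariant, it contains a non-empty open set $\mathcal Y_w\times\mathcal X_w$, with $b\in\mathcal Y_w$, on which $\beta$ is defined and invertible. Shrink $\mathcal X_w$ so that its points satisfy $h(e,x)\ne0$ and lie outside the span of $a$ and $e$. Let
$$\mathcal U=\Big\{\gamma\in\prod_{w\ne w_0}K_w:\ \gamma_wa\in\mathcal X_w\text{ for all }w\in S\Big\}.$$
This is a non-empty open subset of $G(\mathbb A')$. Fix $\gamma\in G(k)\cap\mathcal U$ and put $x=\gamma a$. We will join $a$ to $x$ by three edges.

**Step 3: the first edge.** We look for $y=\sigma b$, with $\sigma\in\Gamma'\cap G^{a,e}$, such that $y\in\mathcal Y_w$ for $w\in S$ and $y,x$ are independent modulo every $\mathfrak p\notin S$.

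Every such $y$ is orthogonal to $e$. Pairing a linear relation with $e$ shows that independence is automatic when $h(e,x)$ is a unit at $\mathfrak p$. This leaves finitely many primes.

At each of them, work in the reduction of $\{a,e\}^\perp$, which has rank at least $4$. The projection of $x$ lies in a non-degenerate submodule of rank $2$. The complement of that submodule contains a vector of norm $h(b',b')$. By Hensel's lemma and Witt's theorem, this vector is the reduction of $\sigma_{\mathfrak p}b'$ for some $\sigma_{\mathfrak p}\in K_{\mathfrak p}\cap G^{a,e}$. Then $\sigma_{\mathfrak p}b$ and $x$ are independent modulo $\mathfrak p$.

Strong approximation in $G^{a,e}$ now gives $\sigma$ close to these $\sigma_{\mathfrak p}$ and close to $1$ on $S$. The pair $(a,y)$ is an edge.

**Step 4: the other two edges.** We claim that for every $w\ne w_0$ there is a local $z$ with $(z,y),(z,x)\in K_w(a,b)$. For $w\in S$ this holds by construction.

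Let $\mathfrak p\notin S$. Choose $x_0$ in the integral span of $a,b$ with $h(a,x_0)=h(a,b)$ and $h(b,x_0)=h(y,x)$. The lattice $\{a,b\}^\perp\cap M_{\mathfrak p}$ contains a hyperbolic plane. Hence it contains a primitive vector $u$ of norm $h(a,a)-h(x_0,x_0)$. The pairs $(b,x_0+u)$ and $(y,x)$ have the same Gram matrix, and both are independent modulo $\mathfrak p$. So an isometry of $M_{\mathfrak p}$ carries the first to the second. The image $z$ of $a$ is an integral point of $Z(y,x)$. Any integral point satisfies the claim, again by Witt's theorem.

These conditions define a non-empty open set of $\mathbb A'$-points of $Z(y,x)$. By (R) and (F1), it contains a rational point $z$. By Step 1, $(z,y)$ and $(z,x)$ are edges. Thus $a\sim y\sim z\sim x$, and so $\gamma\in\Delta$.

**Step 5: conclusion.** We have shown that $\Delta\supset G(k)\cap\mathcal U$. Since $G(k)$ is dense in $G(\mathbb A')$, it follows that $\Delta$ is the intersection of $G(k)$ with an open subgroup of $G(\mathbb A')$. That subgroup contains the compact archimedean factors, which are connected. Hence $\Delta$ is a congruence subgroup.

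### 3.2 The Remaining Real Forms

Property (R) was used only for the non-compactness of $G^{a,b}$, $G^{a,e}$ and $G^{y,x}$, and for a $k_{w_0}$-point of $Z(y,x)$. In the excluded case we arrange these by choosing $g$, $e$ and $\sigma$ carefully.

Here $V\otimes k_{w_0}=\operatorname{Hom}(\mathbb R^2,E)$ for a real quadratic space $E$, and $h(u,x)$ is the bilinear form $(us,xs')$ on $\mathbb R^2$. After a change of sign, $W$ corresponds to a subspace of signature $(p,q)$ with $q\in\{2,3\}$ and $p\ge7$. Write $\operatorname{pos}$ for the positive index of a real form.

**Lemma 3.1.** *Let $U\le V$ have rank at least $4$ and real rank at least $2$. Let $u,x\in X(k)$ have non-zero projections $u',x'$ to $U$, and put $J=h(u',u')$. Assume that $\operatorname{pos}J\ge1$, or that $U=V$ and $u=a$. Then every non-empty open subset of $G_U(\mathbb A')$ contains $\sigma\in G_U(k)$ such that:*

*(i) the Gram matrix of $(\sigma u,x)$ has positive index greater than $\operatorname{pos}h(a,a)$;*

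*(ii) if $\operatorname{pos}J\ge1$, the matrix $\begin{pmatrix}J&t\\ t^{\top}&J\end{pmatrix}$, where $t=h(\sigma u,x)-h(u-u',u-u')$, has positive index at least $2$.*

*Proof.* Let $E_U\le E$ correspond to $U$. Choose an isotropic $\varepsilon_+\in E_U$ which is neither in the plane $x'(\mathbb R^2)$ nor orthogonal to it. Complete it to a hyperbolic pair $\varepsilon_\pm$ in $E_U$, with orthogonal complement $E_0$ in $E_U$. Let $f_\lambda\in G_U(\mathbb R)$ scale $\varepsilon_\pm$ by $\lambda^{\pm1}$ and fix their complement.

Choose $s_0$ with $u's_0$ positive, and $s_1\ne0$ with $xs_1\perp\varepsilon_+$. The $E_0$-component of $xs_1$ is non-zero, and $E_0$ is indefinite. By Witt's theorem there is $\sigma_0\in G_U(\mathbb R)$ such that:

- $\sigma_0u's_0\in E_0$;
- $\sigma_0u'(\mathbb R^2)$ is not orthogonal to $\varepsilon_-$;
- $(\sigma_0us_0,xs_1)$ equals any prescribed real number $\tau$.

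If $u=a$ is negative definite, take any $s_0\ne0$; then $\tau$ plays no role.

We have
$$(f_\lambda\sigma_0us,xs')=\lambda\,\xi(s)\eta(s')+B(s,s')+O(1/\lambda),$$
where $\xi,\eta$ are non-zero linear forms vanishing at $s_0,s_1$ respectively, and $B(s_0,s_1)=\tau$. Consider either of the two $4\times4$ matrices, with $\sigma=f_\lambda\sigma_0$. For large $\lambda$, its positive index exceeds that of its restriction to the span of $(s_0,0)$ and $(0,s_1)$. To see this, adjoin a vector on which $\xi=\eta=1$.

This gives (ii), since $J(s_0,s_0)>0$. It also gives (i), on taking $\tau=0$ if $h(a,a)$ is positive definite and $\tau$ large otherwise.

These conclusions persist on $\mathcal V_1f_\lambda\mathcal V_2$ for all large $\lambda$, where $\mathcal V_1$ and $\mathcal V_2$ are fixed small neighbourhoods of $1$ and $\sigma_0$. By strong approximation and the Howe–Moore theorem, $G_U(\mathbb R)$ is mixing on $G_U(k)\backslash G_U(\mathbb A)$. So for large $\lambda$, some rational point lies both in $\mathcal V_1f_\lambda\mathcal V_2$ and in the given open set. ∎

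First choose $g$ by the lemma, with $U=V$ and $u=x=a$. Then $\operatorname{pos}h(b',b')\ge1$, so $G^{a,b}$ is non-compact at $w_0$. Choose $e$ positive definite at $w_0$, so that $G^{a,e}$ has real rank $q$.

In Step 3, choose $\sigma$ by the lemma, with $U=\{a,e\}^\perp$ and $u=b$. By (i), $G^{y,x}$ is non-compact. The matrix in (ii) is the Gram matrix which the projections of $y,x$ to $z^\perp$ must have when $z\in Z(y,x)$. Its positive index is at least $2$, so it is realized in signature $(p,q)$. Witt's theorem then gives a real point of $Z(y,x)$. This completes the proof of Theorem 2.2. ∎

## 4. Sub-lattices of Small Co-volume

We prove Theorem 2.3. Throughout this section $n$ is large. Although $\Gamma$ has no unipotent elements, its closure $K$ has many.

### 4.1 Frames

If $D$ splits at $\mathfrak p$, we use Morita equivalence to regard $V\otimes k_{\mathfrak p}$ as a symmetric or alternating space over $D_{\mathfrak p}:=k_{\mathfrak p}$. Otherwise put $D_{\mathfrak p}=D\otimes k_{\mathfrak p}$. Let $R_{\mathfrak p}$ be the valuation ring of $D_{\mathfrak p}$, and let $\pi$ be a uniformizer of $k_{\mathfrak p}$.

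A *frame* is a family of mutually orthogonal hyperbolic pairs $e_i,f_i$ with $h(e_i,f_i)=1$. Here $h$ may first be multiplied by an element of $k_{\mathfrak p}^\times$. For $u,u'$ in a totally isotropic subspace put
$$X(u,u')z=u\,h(u',z)-\epsilon\,u'h(u,z).$$
Then $X(u,u')^2=0$, and $1+X(u,u')$ is an isometry. Let $E(u,u')\in G(k_{\mathfrak p})$ be its unipotent lift. Suppose that $u,u'$ are orthogonal to the isotropic vectors $e,f$. A direct computation gives
$$[E(u,e),E(f,u')]=E(u\,h(e,f),u'). \tag{6}$$
The *root elements of level $\pi^t$* are the $E(u\alpha,u')$ with $\alpha\in\pi^tR_{\mathfrak p}$, where $u,u'$ are frame vectors from different pairs.

**Lemma 4.1.** *Let $m=\lfloor n/5\rfloor$. For every $\mathfrak p$ there is a frame of $m$ pairs for which one of the following holds.*

*(a) $D$ splits at $\mathfrak p$, and $P_{\mathfrak p}$ contains the root elements of level $1$.*

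*(b) $e(P_{\mathfrak p})\ge q_{\mathfrak p}^{n^2/20}$, and $P_{\mathfrak p}$ contains the root elements of level $\pi^2$.*

*Proof.* The group $P_{\mathfrak p}$ is the stabilizer of a point in the apartment of a maximal frame, with $\rho$ pairs say. Let $x_1,\dots,x_\rho$ be the coordinates of this point, and put $x(e_i)=x_i$ and $x(f_i)=-x_i$. By [BT72, §10.1], $E(u\alpha,u')\in P_{\mathfrak p}$ exactly when
$$\operatorname{ord}_\pi\alpha+x(u)+x(u')\ge0.$$
After rescaling the pairs, $0\le x_i<1$. So the root elements of level $\pi^2$ always lie in $P_{\mathfrak p}$.

Let $\overline M$ be the reductive quotient attached to $P_{\mathfrak p}$. We claim that either (a) holds or $\dim G-\dim\overline M\ge n^2/5$.

Suppose that $D$ splits, so $\rho\ge n-2$. If $m$ of the $x_i$ are $0$, then (a) holds. If $m$ of them are $\frac12$, then (a) holds after replacing $f_i$ by $f_i\pi$ and $h$ by $\pi^{-1}h$. Otherwise at least $n/2$ of them lie outside $\frac12\mathbb Z$. For any two of these, one of $x_i\pm x_{i'}$ is not an integer, and the corresponding two opposite roots are absent from $\overline M$. The claim follows.

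Suppose that $D$ does not split, so $\rho\ge(n-3)/2$. Each of the $2\rho(\rho-1)$ roots $\pm x_i\pm x_{i'}$ has multiplicity $4$ in $G$ and at most $2$ in $\overline M$. The claim again follows.

Finally, by [Pr89, §2],
$$e(P_{\mathfrak p})=q_{\mathfrak p}^{(\dim\overline M+\dim\overline{\mathcal M})/2}\big/\,|\overline M(\mathbb F_{q_{\mathfrak p}})|,$$
where $\overline{\mathcal M}$ is the reductive quotient of a special parahoric subgroup of the quasi-split inner form, and $\dim\overline{\mathcal M}\ge\dim G-2n$. Since $|\overline M(\mathbb F_{q_{\mathfrak p}})|\le q_{\mathfrak p}^{\dim\overline M+n}$, the codimension bound gives (b). ∎

Let $\mathfrak c$ be the product of $\mathfrak p^2$ over the primes where (a) fails. By (2),
$$N\mathfrak c\le\nu^{40/n^2}. \tag{7}$$

### 4.2 Products of Matrices

Put $R=\prod R_{\mathfrak p}$. For $y\in R^l$, write $y^*$ for its conjugate transpose.

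**Lemma 4.2.** *Let $A,B$ be open additive subgroups of $M_l(R)$, of index at most $J$. There are open right submodules $Y,Y'\le R^l$, of index at most $J^{4/l}$, such that $yy'^*$ lies in the closed additive span of $AB$ for all $y\in Y$ and $y'\in Y'$.*

*Proof.* For a continuous bi-additive pairing $\xi$ of profinite abelian groups into $\mathbb R/\mathbb Z$, let $|\xi|$ be the common index of its two kernels.

Let $\Xi$ be the group of characters of $M_l(R)$ which vanish on $AB$. View $\xi\in\Xi$ as the pairing $\xi(yy'^*)$ on $R^l\times R^l$. Its kernels are right submodules, also after restriction to a pair of right submodules. The pairing $(a,b)\mapsto\xi(ab)$ is the sum of $l$ copies of $\xi$, and it vanishes on $A\times B$. Hence $|\xi|\le J^{2/l}$.

Take $\xi_1\in\Xi$ with $|\xi_1|$ maximal, and let $Y_1,Y_1'$ be its kernels. We claim that the restriction $\xi^\circ$ of any $\xi\in\Xi$ to $Y_1\times Y_1'$ satisfies $|\xi^\circ|\le|\xi_1|^{1/2}$.

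Consider $\Psi=(\xi+\xi_1)\oplus(-\xi)$, for which $|\Psi|\le|\xi_1|^2$. On the left take the subgroups
$$F_1=\{(y,y):y\in Y_1\}\ \le\ F_2=\{(y,y):y\in R^l\}\ \le\ F_3=\{(y,z):y-z\in Y_1\}.$$
Define $F_i'$ on the right in the same way. Then $\Psi$ vanishes on $F_1\times F_2'$ and on $F_2\times F_1'$. Its restrictions to $F_3\times F_1'$, $F_2\times F_2'$ and $F_1\times F_3'$ have sizes $|\xi^\circ|$, $|\xi_1|$ and $|\xi^\circ|$. Filtering the image of $F_3$ in the dual of $F_3'$ gives $|\Psi|\ge|\xi^\circ|^2|\xi_1|$. This proves the claim.

Repeat the argument on $Y_1\times Y_1'$, and so on, until all the restrictions vanish. The resulting submodules have index at most $(J^{2/l})^{1+1/2+1/4+\cdots}=J^{4/l}$. Pontryagin duality finishes the proof. ∎

**Proposition 4.3.** *There are integers $r_{\mathfrak p}\ge0$ with*
$$\prod q_{\mathfrak p}^{r_{\mathfrak p}}\le j^{c/n^2}(N\mathfrak c)^c,$$
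*and for every $\mathfrak p$ a frame of $12$ pairs whose root elements of level $\pi^{2r_{\mathfrak p}}$ lie in $K$.*

*Proof.* Divide the frames of Lemma 4.1 into $12$ blocks of $l=\lfloor m/12\rfloor$ pairs. Taking all primes together, each block gives two free $R$-modules of rank $l$, spanned by its $e$'s and by its $f$'s. Call these *half-blocks*.

For half-blocks $U,U'$ from different blocks, the elements $E(u,u')$ generate a copy of the additive group $M_l(R)$. The group $P$ contains $M_l(\mathfrak cR)$. So $K$ meets this copy in index at most $J=j(N\mathfrak c)^{4l^2}$.

By (6), commutators through a third block are matrix products. Lemma 4.2 therefore gives submodules $Y\le U$ and $Y'\le U'$, of index at most $J^{4/l}$, with $E(Y,Y')\subset K$. For each half-block $U$, intersect the boundedly many submodules so obtained, and call the result $U^\circ$.

Write the product of the $24$ indices $[U:U^\circ]$ as $\prod q_{\mathfrak p}^{s_{\mathfrak p}}$, according to their local components. It is at most $J^{c/l}$. Put $r_{\mathfrak p}=\lfloor2s_{\mathfrak p}/l\rfloor$. Then $\prod q_{\mathfrak p}^{r_{\mathfrak p}}\le J^{c/l^2}$, as required.

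Fewer than $l/2$ elementary divisors of $U^\circ_{\mathfrak p}$ in $U_{\mathfrak p}$ have exponent greater than $r_{\mathfrak p}$. So $U_{\mathfrak p}$ has a direct summand of rank greater than $l/2$ whose multiple by $\pi^{r_{\mathfrak p}}$ lies in $U^\circ_{\mathfrak p}$. The two summands belonging to one block pair non-trivially over the residue field. Hence they contain vectors $e,f$ with $h(e,f)=1$. These $12$ pairs form the desired frame. ∎

### 4.3 From Root Elements to Open Subgroups

Fix $\mathfrak p$ and write $r=r_{\mathfrak p}$. Let $V'$ be the span of the frame just constructed. Let $\mathcal G_{\mathfrak p}\le G_{V'}(k_{\mathfrak p})$ be the parahoric subgroup at the origin of its apartment. It preserves the lattice spanned by the frame.

**Lemma 4.4.** $[\mathcal G_{\mathfrak p}:K\cap\mathcal G_{\mathfrak p}]\le\big(q_{\mathfrak p}^{r+1}|2|_{\mathfrak p}^{-1}\big)^c$.

*Proof.* We may work in the isometry group of $V'$, at the cost of a factor $2$. Let $\mathcal N$ be the closed group generated by the root elements $1+X$ of level $\pi^{2r}$. Let $\mathfrak n$ be the $\mathcal O_{\mathfrak p}$-span of the $\mathcal N$-conjugates of these $X$. Let $\mathfrak g$ be the lattice of integral matrices in the Lie algebra. The identity
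$$(1+X)X'(1-X)-(1-X)X'(1+X)=2[X,X']$$
shows that $\mathfrak n$ contains twice the brackets of these generators.

The $X(u\alpha,u')$ with $\alpha\in R_{\mathfrak p}$, together with their brackets, span a lattice containing $2\pi\mathfrak g$. Indeed, the brackets include $X(e_i\alpha,e_i)$ and $X(f_i\alpha,f_i)$, which give twice the remaining off-diagonal entries. They also include
$$H_i(\alpha\beta)-H_{i'}(\beta\alpha)\qquad\text{and}\qquad H_i(\alpha\beta)+H_{i'}(\overline{\beta\alpha}),$$
where $H_i(\alpha)$ is the diagonal element sending $e_i$ to $e_i\alpha$ and vanishing on the other pairs. These yield $H_i(\alpha+\bar\alpha)$ and $H_i(\alpha\beta-\beta\alpha)$. Such traces and commutators span a module containing $2\pi R_{\mathfrak p}$. Consequently $\mathfrak n\supset\pi^s\mathfrak g$, where $s=\operatorname{ord}_\pi(4\pi^{4r+1})$.

Let $1+Z$ be an isometry with $Z\equiv0\pmod{\pi^t}$ and $t>2s$. Its adjoint satisfies $Z+Z^*=-Z^*Z$. So $Z$ is congruent modulo $\pi^{t+1}$ to $(Z-Z^*)/2\in\pi^t\mathfrak g$. Write the latter as $\sum t_iX_i$, where $\pi^{t-s}\mid t_i$ and the $X_i$ are conjugates of generators. Then $\prod(1+t_iX_i)$ lies in $\mathcal N$ and is congruent to $1+Z$ modulo $\pi^{t+1}$.

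By successive approximation, $\mathcal N$ contains the principal congruence subgroup of level $\pi^{2s+1}$. Since $\dim V'=24$, the bound follows. ∎

### 4.4 Proof of Theorem 2.3

We first construct $W$ as an abstract space. Fix $\mathfrak p_0\mid2$. Choose a quadratic extension $k'=k(i)$, with $\theta=i^2\in k$ negative at all real places and a non-square at $\mathfrak p_0$. In cases (II) and (III), take for $i$ a pure quaternion in $D$. This is possible by weak approximation.

Class field theory gives $\alpha_1,\dots,\alpha_6\in k^\times$, with any prescribed signs, such that $-\alpha_1\cdots\alpha_6$ is a local norm from $k'$ at every $\mathfrak p\ne\mathfrak p_0$. The product formula is met by the choice at $\mathfrak p_0$. The Hermitian form $\langle\alpha_1,\dots,\alpha_6\rangle$ over $k'$ is then hyperbolic at all these primes. So is the form $W$, defined in the three cases as
$$\langle1,-\theta\rangle\otimes\langle\alpha_1,\dots,\alpha_6\rangle,\qquad\langle\alpha_1,\dots,\alpha_6\rangle,\qquad\langle\alpha_1i,\dots,\alpha_6i\rangle.$$
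Choose the signs so that $W$ embeds in $V$ at all archimedean places and has real rank at least $2$ at $w_0$. By the Hasse principle, $W$ embeds in $V$. Its group $L$ is an inner form of type $C_6$ or $D_6$.

Let $T'$ consist of the primes dividing $2\mathfrak c$ and those with $r_{\mathfrak p}>0$. For every $\mathfrak p$ we choose a local embedding of $W$ in $V$ and a parahoric subgroup $P'_{\mathfrak p}\le L(k_{\mathfrak p})$.

- If $\mathfrak p\notin T'$, identify $W\otimes k_{\mathfrak p}$ with the span of six pairs of the frame in Proposition 4.3. Since $2$ is a unit, their root elements generate a hyperspecial subgroup $P'_{\mathfrak p}$, and it lies in $K$.
- If $\mathfrak p\in T'$, embed $W\otimes k_{\mathfrak p}$ in the hyperbolic space $V'$, and let $P'_{\mathfrak p}$ be an Iwahori subgroup. Every compact pro-$p$ subgroup of $G_{V'}(k_{\mathfrak p})$ lies in an Iwahori subgroup, and so is conjugate into $\mathcal G_{\mathfrak p}$. We may therefore assume that the pro-$p$ radical of $P'_{\mathfrak p}$ lies in $\mathcal G_{\mathfrak p}$. Its index in $P'_{\mathfrak p}$ and the factor $e(P'_{\mathfrak p})$ are both at most $q_{\mathfrak p}^c$. Lemma 4.4 then gives
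$$e(P'_{\mathfrak p})\,[P'_{\mathfrak p}:K\cap P'_{\mathfrak p}]\le\big(q_{\mathfrak p}^{r_{\mathfrak p}+1}|2|_{\mathfrak p}^{-1}\big)^c.$$

Now fix any global embedding of $W$. Outside a finite set $\Sigma\supset T'$, the intersection $K\cap L(k_{\mathfrak p})$ is already hyperspecial, and we take it as $P'_{\mathfrak p}$. For $\mathfrak p\in\Sigma$, (F2) gives $g_{\mathfrak p}\in G(k_{\mathfrak p})$ carrying the global embedding to the chosen local one. Put $g_{\mathfrak p}=1$ elsewhere. By strong approximation there is $g\in G(k)\cap K(g_{\mathfrak p})_{\mathfrak p}$. After replacing $W$ by $gW$, all the local estimates hold simultaneously.

Apply Prasad's formula to $L$. The hyperspecial factors contribute at most $\zeta_k(2)^6\le2^{6d_k}$. So the co-volume of $L(k)\cap K$ is at most
$$(2^{d_k}\mathcal D_k)^c\prod_{\mathfrak p\in T'}\big(q_{\mathfrak p}^{r_{\mathfrak p}+1}|2|_{\mathfrak p}^{-1}\big)^c\le\Big(2^{d_k}\mathcal D_k\,N\mathfrak c\prod_{\mathfrak p}q_{\mathfrak p}^{r_{\mathfrak p}}\Big)^{c}.$$
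By (2), (7) and Proposition 4.3, this is at most $(\nu j)^{c/n^2}$. This proves Theorem 2.3, and with it Theorem 1.1. ∎

## 5. Between Powers and Logarithms

*Proof of Corollary 1.3.* Fix $\Lambda$ and an admissible $W$ of rank $5$. Such a $W$ exists by weak approximation, and $\dim G_W=\kappa$.

The principal congruence subgroup $\Lambda(I)$ has $v\asymp(NI)^{\dim G}$ and $v_W=O((NI)^\kappa)$. So (a) follows from Theorem 1.2.

For (b), fix a prime $\mathfrak p$ and put $\Lambda_i=(\Lambda\cap G_W)\Lambda(\mathfrak p^i)$. The indices $[\Lambda:\Lambda_i]$ tend to infinity, since $W\ne V$. The groups $\Lambda_i\cap G_W$ do not depend on $i$, and the sets $S$ of Lemma 2.1 have bounded size. By (5), $d(\Lambda_i)$ is bounded. For any $\Gamma$ in the class, $\Gamma\cap\phi(\Lambda_i)$ has bounded index in $\phi(\Lambda_i)$, which proves (b). ∎

The order $1/n^2$ of the exponent in Theorem 2.3 cannot be improved. Take $\Gamma=\phi(\Lambda(\mathfrak p))$ with $\mathfrak p$ large. For every admissible $W$, the closure of $\Lambda(\mathfrak p)\cap G_W$ at $\mathfrak p$ is a pro-$p$ group. It therefore has index at least $q_{\mathfrak p}-1$ in an Iwahori subgroup, and so $v_W\gg q_{\mathfrak p}\asymp v^{1/\dim G}$. A bound of the form $v^{o(1)}$ for a fixed $H$ would thus need a different source of generators.

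Finite quotients are no obstruction to such a bound. Section 2.2 shows that $d(\widehat\Gamma)=O_H(\log v)$ for the lattices considered there. For them, the logarithmic bound is therefore equivalent to the existence of a finite index subgroup with $O_H(\log v)$ generators.

This is close to Lubotzky's question whether a high rank lattice has arbitrarily small finite index subgroups with boundedly many generators (see [BFMvL23]). Corollary 1.3(b) does not answer it, because the subgroups constructed there have infinite intersection.
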